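\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Generic points on curves of translation surfaces]{Birkhoff and Oseledets generic points on curves of translation surfaces}
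\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s\mapsto x_s$ be a $C^2$ curve in a stratum of translation surfaces, and suppose that the real period class of $x_s$ pairs non-trivially with its derivative. We prove that almost every $x_s$ without vertical saddle connections is Birkhoff generic for the Teichm\"uller flow and Oseledets generic for the Kontsevich--Zorich cocycle, with respect to an affine invariant measure. For analytic curves whose real periods satisfy no linear relation, this is the Masur--Veech measure. This gives a solution, in every stratum, to a problem of Fr\k{a}czek, Shi and Ulcigrai.

As an application, almost every interval exchange on such an analytic curve exhibits the full deviation spectrum of Zorich. This covers the curve $(s,s^2,\ldots,s^d)$ for every irreducible permutation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
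\tableofcontents

\section{Introduction}

\subsection{Deviation of ergodic sums on curves}
Let $\pi$ be an irreducible permutation of $\{1,\ldots,d\}$. Given $\lambda\in\R^d_+$, cut an interval into consecutive pieces $I_1,\ldots,I_d$ of lengths $\lambda_1,\ldots,\lambda_d$. The interval exchange $T_\lambda$ rearranges them according to $\pi$. It translates $I_a$ by $(\Omega\lambda)_a$, where $\Omega$ is the matrix of the alternating form
\[
Q(u,v)=u\cdot\Omega v=\sum_{a<b,\ \pi(a)>\pi(b)}(u_av_b-u_bv_a).
\]
The rank of $Q$ is $2g$, where $g$ is the genus of a suspension of $T_\lambda$. We regard a vector $f\in\Omega\R^d$ as a function which is constant on each $I_a$, and write $S_Nf=\sum_{i<N}f\circ T_\lambda^i$.

Zorich \cite{Zo} showed that for Lebesgue almost every $\lambda$ these sums grow like powers of $N$. The powers are Lyapunov exponents of the Kontsevich--Zorich cocycle for the Masur--Veech measure. By Forni \cite{Fo} and Avila and Viana \cite{AV} they satisfy $1=\theta_1>\dots>\theta_g>0$. Guided by Mahler's problem in Diophantine approximation, Minsky and Weiss \cite{MW} asked which curves inherit the behaviour of a typical interval exchange. They proved unique ergodicity almost everywhere on the curve $(s,s^2,\ldots,s^d)$ when $\pi(a)=d+1-a$. We show that the whole deviation spectrum is inherited.

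\begin{theorem}[Deviation spectrum]\label{thm:dev}
Let $Z\subset\R^d_+$ be a connected analytic submanifold which spans $\R^d$ and on which the one-form $Q(\lambda,d\lambda)$ is not identically zero. For almost every $\lambda\in Z$ there are subspaces $\Omega\R^d=F_1\supset\dots\supset F_{g+1}$, each of codimension one in the previous one, such that
\[
\limsup_{N\to\infty}\frac{\log\|S_Nf\|_\infty}{\log N}=\theta_i\qquad(f\in F_i\setminus F_{i+1},\ 1\le i\le g),
\]
and such that $\|S_Nf\|_\infty$ is bounded for $f\in F_{g+1}$.
\end{theorem}

\begin{remark}
For $\lambda(s)=(s,\ldots,s^d)$ we have $Q(\lambda,\lambda')=\sum(b-a)s^{a+b-1}>0$, the sum being over the inversions of $\pi$. So the theorem applies to this curve for every $\pi$. The hypothesis on the one-form is automatic if $\dim Z>d-g$, since its failure makes the tangent spaces of $Z$ isotropic.
\end{remark}

\subsection{Generic points for the Teichm\"uller flow}
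Let $\cH$ be a connected component of a stratum of unit area translation surfaces, with underlying surface $S$ of genus $g$ and singular set $\Sigma$. Marked points are allowed. The periods $\xi+i\zeta\in H^1(S,\Sigma;\C)$ give local coordinates, and the area is $\langle\xi,\zeta\rangle=\int_S\xi\wedge\zeta$. The group $\SL_2(\R)$ acts on $\cH$. Put
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad P=\{g_tu_r:t,r\in\R\}.
\]
By Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, every $\SL_2(\R)$-orbit closure is an \emph{affine invariant submanifold} $\cM$. This is a properly immersed submanifold, described locally by a condition $\xi+i\zeta\in L\otimes\C$, which supports a natural ergodic probability measure $\nu_\cM$. We call the real subspaces $L$ the \emph{tangent spaces} of $\cM$ and write $\dim\cM=\dim L$. The measure $\nu_\cH$ is the Masur--Veech measure.

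The Kontsevich--Zorich cocycle $A(t,x)$ is the identity map of $H^1(S;\R)$, with the Hodge norm of $x$ on the source and that of $g_tx$ on the target. Let $\theta_1(\cM)\ge\dots\ge\theta_{2g}(\cM)$ be its exponents for $\nu_\cM$.

\begin{definition}
A surface $x\in\cH$ is \emph{Birkhoff generic} for $\nu_\cM$ if
\[
\frac1T\int_0^T\varphi(g_tx)\,dt\to\int\varphi\,d\nu_\cM\qquad\text{for all }\varphi\in C_c(\cH).
\]
It is \emph{Oseledets generic} for $\nu_\cM$ if $\frac1t\log\|\wedge^kA(t,x)\|\to\theta_1(\cM)+\dots+\theta_k(\cM)$ for all $k\le 2g$.
\end{definition}

Chaika and Eskin \cite{CE} proved both properties for almost every rotation of any given surface. Their method has been developed extensively on homogeneous spaces. There, Solan and Wieser \cite{SW} proved Birkhoff genericity on non-degenerate analytic curves in the space of lattices, and Shah and Yang \cite{SY} studied affine subspaces.

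Much less is known for curves in strata which leave their $\SL_2(\R)$-orbit. Minsky and Weiss \cite{MW} obtained recurrence under a positivity condition which involves every invariant measure of the vertical flow; see also Fr\k{a}czek \cite{Fr} and R\"uhr \cite{Ru}. Fr\k{a}czek, Shi and Ulcigrai \cite{FSU} proved Birkhoff and Oseledets genericity for certain curves of branched covers of tori, where the dynamics on the base is homogeneous. They pointed out that finding conditions for Birkhoff genericity on general curves of translation surfaces was wide open.

\subsection{The main result}
Let $s\mapsto x_s$ be a curve in $\cH$ with periods $\xi(s)+i\zeta(s)$. We call $\langle\xi(s),\xi'(s)\rangle$ its \emph{flux} at $s$. Circles and horocycles $s\mapsto u_sx$ have flux $\pm1$.

\begin{theorem}[Genericity along curves]\label{thm:main}
Let $s\mapsto x_s$ be a $C^2$ curve in $\cH$. For almost every $s$ such that the flux at $s$ is non-zero and $x_s$ has no vertical saddle connection, there is an affine invariant submanifold $\cM=\cM(s)$ with the following properties.
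\begin{enumerate}
\item $x_s$ is Birkhoff generic for $\nu_\cM$.
\item $x_s$ is Oseledets generic for $\nu_\cM$.
\item The forward orbit of $x_s$ is asymptotic to that of a surface in $\cM$, and $\xi(s)$ lies in a tangent space of $\cM$.
\end{enumerate}
\end{theorem}

Altogether there are only countably many tangent spaces of affine invariant submanifolds, and a vertical saddle connection imposes an integral linear relation on $\xi$. This identifies the measure in the non-degenerate case.

\begin{corollary}
Suppose that the curve lies in an affine invariant submanifold $\cM_0$, and that $\{s:\xi(s)\in L\}$ is a null set whenever $\dim L<\dim\cM_0$. Then $\cM(s)=\cM_0$ for almost every $s$ as in Theorem~\ref{thm:main}. In particular, if the curve is analytic, the classes $\xi(s)$ span $H^1(S,\Sigma;\R)$, and the flux is not identically zero, then almost every $x_s$ is Birkhoff and Oseledets generic for the Masur--Veech measure.
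\end{corollary}

\begin{remark}
Neither condition on $s$ can be omitted. A vertical saddle connection makes the orbit diverge. Next, the invariant measures of Keane's non-uniquely ergodic interval exchange \cite{Ke2} form a segment. Its suspensions have flux zero and no vertical saddle connections, and they all diverge by Masur's criterion \cite{Ma}.
\end{remark}

\subsection{Ingredients of the proof}
There are four steps.
\begin{itemize}
\item \textbf{Recurrence.} We first need almost every orbit to return to a compact set. The flux only controls an average over the surface, so the non-divergence arguments of \cite{KMS,MW0,MW} do not apply directly. We run a combinatorial version of them on the part of the surface which is sheared positively, and show that this part grows until it sees every singularity.
\item \textbf{Shadowing and unipotent invariance.} As in \cite{MW}, tangent lines of the curve are then realized as horocycles. From time $t$ to time $\frac32t$ the curve follows horocycles up to an exponentially small error. Unipotent invariance of limit measures follows as in \cite{CE}; our formulation by conditional expectations is close to that of \cite{SW}.
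\item \textbf{A dichotomy for Margulis functions.} The functions of \cite{EMM} are only controlled along $\SL_2(\R)$-orbits, and there is no linear representation in which to linearize as in \cite{SW}. We show that along almost every orbit each of them is either polynomially bounded or exponentially large. With the measure classification of \cite{EM} this gives Birkhoff genericity. In the exponential case we show that the orbit follows a single linear sheet forever.
\item \textbf{Lyapunov exponents on blocks.} A theorem of Bonatti, Eskin and Wilkinson \cite{BEW} gives the growth of the cocycle on time intervals where shadowing is valid. Overlapping intervals are joined by a form of the avalanche principle of Goldstein and Schlag \cite{GS}.
\end{itemize}

\subsection{Further research}
Our method says nothing about curves of identically zero flux. Some of them are non-degenerate when $g\ge2$, and we leave this case open.

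\begin{problem}
Does genericity hold almost everywhere on every analytic curve whose real periods span $H^1(S,\Sigma;\R)$?
\end{problem}

\begin{problem}
In Theorem~\ref{thm:dev}, is almost every $T_\lambda$ weakly mixing when $g\geq2$?
\end{problem}

\subsection{Structure of the article}
Notation and quoted results are collected in \S\ref{sec:prelim}. In \S\ref{sec:pinch} we prove two elementary lemmas, which give recurrence in \S\ref{sec:rec}. Later sections use only Theorem~\ref{thm:rec} from this part. Shadowing and unipotent invariance occupy \S\ref{sec:shadow}. Parts (1) and (3) of Theorem~\ref{thm:main} are proved in \S\ref{sec:birk}, part (2) in \S\ref{sec:osel}, and Theorem~\ref{thm:dev} in \S\ref{sec:app}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Interval exchanges and words}
Normalize $\sum\lambda_a=1$. Write $T=T_\lambda$, $I_a=[l_a,l_a+\lambda_a)$ and $\omega=\Omega\lambda$. The points $l_2,\ldots,l_d$ are the \emph{division points}. A \emph{connection} is a relation $T^ml_a=l_b$ with $m\ge1$ and $b\ge2$. If there is none, all forward orbits are dense \cite{Ke1}.

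For a word $w=w_0\ldots w_m$ in the letters $1,\ldots,d$, of length $|w|=m+1$, put
\[
L_i=l_{w_i}-\sum_{j<i}\omega_{w_j},\qquad R_i=L_i+\lambda_{w_i},\qquad I_w=\bigcap_{i=0}^m[L_i,R_i).
\]
The \emph{cylinder} $I_w$ is the set of points whose itinerary starts with $w$. Its length is the \emph{width} of $w$, and $w$ \emph{occurs} if the width is positive. A subword of $w$ is at least as wide as $w$. A word of length $n$ is called an $n$-word. We regard an $(n+1)$-word as an edge from its initial $n$-word to its final $n$-word. The next lemma goes back to Boshernitzan \cite{Bo}.

\begin{lemma}\label{lem:three}
Suppose that $T$ has no connection and $N\ge2$. At most $dN$ words of length $N$ occur. They are the edges of a strongly connected graph, which is a union of at most $3d$ paths along each of which the width of the edges is constant.
\end{lemma}

\begin{proof}
Each division point cuts at most one of the intervals $T^{N-1}I_v$ with $|v|=N-1$. So the number of edges exceeds the number of vertices by at most $d-1$, and the count follows by induction. Strong connectivity follows from density of orbits. At most $2(d-1)$ vertices have in-degree or out-degree larger than one, and at most $3(d-1)$ edges leave these vertices. At any other vertex the incoming and the outgoing edge have the same width.
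\end{proof}

\subsection{Strata}
As usual, we replace $\cH$ by a finite cover which is a manifold; the results quoted below hold in this setting. Curves and orbits are lifted to the space of marked surfaces without comment. On surfaces of any area we use the norm of Avila, Gou\"ezel and Yoccoz \cite{AGY},
\[
\|v\|_x=\sup_\gamma\frac{|v(\gamma)|}{|\xi(\gamma)+i\zeta(\gamma)|}\qquad(v\in H^1(S,\Sigma;\C)),
\]
where $\gamma$ runs over the saddle connections of $x$. It is continuous in $x$ and defines a distance $\dist$. Around the points $x$ of a compact set, the periods give charts which are $\|\cdot\|_x$-balls of uniform radius and in which $\dist$ is comparable to the norm. We use three further properties.
\begin{itemize}
\item[(N1)] $\dist(hx,hy)\le\|h\|^2\dist(x,y)$ for $h\in\SL_2(\R)$.
\item[(N2)] The function $e^{-t}\|w\|_{g_tx}$ is non-increasing in $t$, and $e^t\|w\|_{g_tx}$ is non-decreasing. In particular, for $t\ge0$ the map $g_t$ does not lengthen paths with constant real periods.
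\item[(N3)] For $K\subset\cH$ compact and $\eta>0$ there is $T_0$ with the following property. Suppose that $x,g_tx\in K$ with $t>0$, and that the orbit spends time at least $T_0$ in $K$ in between. Then for real $w$
\[
e^{-t}\|w\|_{g_tx}\le\eta\|w\|_x\ \text{ if }\langle w,\xi\rangle=0,\qquad
e^{-t}\|w\|_x\le\eta\|w\|_{g_tx}\ \text{ if }\langle w,\zeta\rangle=0 .
\]
\end{itemize}
The first two are immediate from the definition. The third is the hyperbolicity of the Teichm\"uller flow, due to Forni \cite{Fo}; see \cite[\S4]{AG} for this norm. The Hodge norm is continuous in $x$ and satisfies $\|A(t,x)^{\pm1}\|\le e^{|t|}$ \cite{Fo}.

\subsection{Invariant submanifolds and Margulis functions}

\begin{theorem}[{\cite[Thm.~1.4]{EM}, \cite[Thm.~2.2, Props.~2.13, 2.16]{EMM}}]\label{thm:EMM}
There are countably many affine invariant submanifolds, and their measures are the only ergodic $P$-invariant probability measures. Every closed $\SL_2(\R)$-invariant set $\cN\subsetneq\cH$, possibly empty, is a finite union of affine invariant submanifolds. For each such $\cN$ there are a function $f=f_\cN:\cH\to[2,\infty]$ and constants $C_0,\kappa_0>0$ such that:
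\begin{itemize}
\item[(M1)] $f=\infty$ on $\cN$, $f$ is bounded on compact subsets of $\cH\setminus\cN$, and the sets $\{f\le R\}$ are relatively compact in $\cH\setminus\cN$;
\item[(M2)] $f(hx)\le C_0\|h\|^{C_0}f(x)$ for $h\in\SL_2(\R)$;
\item[(M3)] $\int_{-1}^1f(g_tu_rx)\,dr\le C_0e^{-\kappa_0t}f(x)+C_0$ for $t\ge0$.
\end{itemize}
\end{theorem}

In \cite{EMM} the contraction inequality is stated for circle averages, with an arbitrarily small contraction factor. It passes to horocycle arcs by (M2), because $g_tu_r$ is the product of a bounded matrix, $g_t$ and a rotation. Iterating over subintervals gives (M3). For a finite union one adds the functions.

In a chart, an affine invariant submanifold is the unit area part of finitely many subspaces $L\otimes\C$, called its \emph{sheets}. Over a compact set their number is bounded.

\begin{lemma}\label{lem:stable}
For $f=f_\cN$ there is $C_1$ such that $f(y)\le f(x)^{C_1}$ whenever $x,y\in\cH$ and $\dist(x,y)\le f(x)^{-C_1}$.
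\end{lemma}

\begin{proof}
Assume $f(x)<\infty$. By (M3) there is $h=g_tu_r$ with $\|h\|\ll f(x)^{1/\kappa_0}$ and $f(hx)\le2C_0$. If $C_1$ is large, (N1) places $hy$ in a fixed compact neighbourhood of the closure of $\{f\le2C_0\}$ in $\cH\setminus\cN$. Thus $f(hy)\ll1$, and (M2) applied to $h^{-1}$ concludes the proof.
\end{proof}

\section{Pinched words}\label{sec:pinch}

In this section and the next, $\lambda(s)$ is a $C^1$ curve of normalized length vectors on a compact interval, and $T_s=T_{\lambda(s)}$. Let $B\ge1$ bound the derivatives of the $\omega_a$ and of the endpoints of all $I_a$ and $T_sI_a$. The functions $L_i,R_i$ of a word $w$ are $B|w|$-Lipschitz in $s$, so its width is $2B|w|$-Lipschitz.

\begin{definition}
A word $w=w_0\ldots w_m$ with $m\ge1$ is \emph{$(\delta,\Delta)$-pinched} at $s$ if its width is at least $\Delta$ and one of the following holds:
\begin{itemize}
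\item $\inf I_w\in\{L_0,L_m\}$ and $|L_0-L_m|\le\delta$;
\item $\sup I_w\in\{R_0,R_m\}$ and $|R_0-R_m|\le\delta$.
\end{itemize}
It is \emph{$c$-fast} on an interval $J$ if the derivatives of $L_0-L_m$ and $R_0-R_m$ have absolute value at least $c|w|$ throughout $J$.
\end{definition}

Geometrically, a pinched word is an almost vertical saddle connection with a wide strip on one side.

\begin{lemma}[Pinching is rare]\label{lem:rare}
Let $\cW$ be a set of words of length at least $m_0$ which are $c$-fast on $J$. Let $0<\delta\le\Delta/2$ and $\Delta\le m_0|J|$. The set of $s\in J$ at which some word of $\cW$ is $(\delta,\Delta)$-pinched has measure at most $160d^2Bc^{-1}(\delta/\Delta)|J|$.
\end{lemma}

\begin{proof}
Reflecting the interval interchanges left and right endpoints, and passing to $T^{-1}$ reverses words. So, at the cost of a factor $4d^2$, we may assume that all words of $\cW$ have the same first letter $a$ and the same last letter $b$, and consider only pinching of the form
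\[
|I_w|\ge\Delta,\qquad\inf I_w=L_0=l_a,\qquad 0\le y_w:=L_0-L_m\le\delta .
\]
Let $\cW'$ consist of those $w\in\cW$ for which there is $s_w\in J$ at which $w$ is pinched in this way, while no proper prefix of $w$ belonging to $\cW$ is. The set in question is covered by the sets $\{|y_w|\le\delta\}$ with $w\in\cW'$, which have measure at most $2\delta/(c|w|)$. The interval
\[
J_w=\{s\in J:|s-s_w|\le\Delta/(20B|w|)\}
\]
has length at least $\Delta/(20B|w|)$. It therefore suffices to show that these intervals are pairwise disjoint.

Suppose that $s\in J_v\cap J_w$ for distinct $v,w\in\cW'$ with $|v|=i+1\le|w|=m+1$. By the Lipschitz bounds, at the parameter $s$ the point $l_a+\Delta/2$ lies in $I_v\cap I_w$. So $v$ is a proper prefix of $w$. Also $|s_v-s_w|\le\Delta/(10B|v|)$, and hence
\[
0\le y_v(s_w)\le\delta+\Delta/5<\Delta .
\]
Now work at $s_w$, and let $U=[l_a,l_a+\Delta)\subset I_w$. The intervals $T^iU$ and $T^mU$ start at $l_b+y_v$ and $l_b+y_w$, so they overlap. It follows that $T^{m-i}U=U+y_w-y_v$. This interval meets $U\subset I_a$ and lies in a single one of $I_1,\ldots,I_d$, so it lies in $I_a$. Thus $y_v\le y_w\le\delta$, and $v$ is pinched at $s_w$. This contradicts the choice of $s_w$.
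\end{proof}

Let $U$ be an interval contained in a cylinder. Its \emph{life} is the largest set of consecutive integers containing $0$ such that, for each $i$ in this set, $T^iU$ lies in a single $I_a$. Negative times are included. The \emph{lifetime} of $U$ is the cardinality of its life.

\begin{lemma}[Sliding]\label{lem:slide}
Fix $T$, an $n$-word $v$, an integer $N\ge n$ and $0<\delta\le\Delta\le\frac12\min_a\lambda_a$. Suppose that no $N$-word has width in $[\delta,2\Delta)$. Suppose that all intervals of length $\delta$ in $I_v$ have lifetime at least $m_0$, and that some but not all have lifetime at least $N$. Then a word of length at least $m_0$ which contains $v$ is $(\delta,\Delta)$-pinched.
\end{lemma}

\begin{proof}
Write $U_x=[x,x+\delta)$. The set of $x$ for which $U_x\subset I_v$ has lifetime at least $N$ is a finite union of closed intervals. After a reflection if necessary, it contains a point $x$ such that, for all $x'<x$ close to $x$, the interval $U_{x'}$ lies in $I_v$ and has lifetime less than $N$.

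Call a time $i$ in the life of $U_x$ \emph{critical} if $T^ix$ is one of the points $l_a$. No time in $[0,n-1]$ is critical, because $x>\inf I_v$. Let $p+1,\ldots,q-1$ be the maximal run of non-critical times in the life which contains $[0,n-1]$. For $x'$ close enough to $x$, the interval $U_{x'}$ lives through any given finite part of this run. Hence the run has fewer than $N$ elements. Each of $p,q$ is either critical or outside the life of $U_x$. So the run is exactly the life of $U_{x'}$ for $x'<x$ close to $x$, and
\[
m_0\le q-p-1<N .
\]
Since $U_x$ has lifetime at least $N$, its life contains a window of $N$ consecutive times which includes the run and one of $p,q$. The latter time is critical. The word read in this window has width at least $\delta$, hence at least $2\Delta$. When its cylinder is transported to time $0$, the left endpoint is $x$. So all points of $[x,x+2\Delta)$ have the same letters at the times $p+1,\ldots,q-1$.

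Consequently $T^q$ translates $[x,x+2\Delta)$, and the initial part of length $\delta$ of the image contains the left endpoint of some $I_b$. Similarly, the initial part of length $\delta$ of $T^{p+1}[x,x+2\Delta)$ contains the left endpoint of some $TI_a$. Let $w$ consist of $a$, the letters of the run, and $b$. In the coordinates of time $0$, its first and last numbers $L_i$ lie in $[x,x+\delta)$, all other $L_i$ are less than $x$, and all $R_i$ are at least $x+2\Delta$. So $w$ is $(\delta,\Delta)$-pinched.
\end{proof}

\section{Recurrence}\label{sec:rec}

A surface $x$ is \emph{recurrent} if $g_tx$ returns to some compact subset of $\cH$ at arbitrarily large times.

\begin{theorem}\label{thm:rec}
In the setting of Theorem~\ref{thm:main}, almost every $x_s$ with non-zero flux and without vertical saddle connections is recurrent.
\end{theorem}

\subsection{Exposed division points}
Near a surface without vertical saddle connections, all surfaces are zippered rectangles over interval exchanges with a fixed irreducible permutation. The lengths $\lambda$ are linear coordinates for $\xi$, and $Q$ corresponds to $\pm\langle\cdot,\cdot\rangle$. Connections correspond to vertical saddle connections, and each downward separatrix first meets the interior of the base interval at a division point. See \cite{Yo} for these facts. After localizing, normalizing and possibly reversing the parameter, we may thus assume that
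\[
\sum_a\lambda_a\omega_a'=Q(\lambda,\lambda')\ge q_0>0 .
\]
For a word $w$ put $D_s(w)=\sum_i\omega'_{w_i}(s)$.

\begin{definition}
A division point $\beta$ is \emph{$(n,\varepsilon,\sigma)$-exposed} at $s$ if there is an $n$-word $u$ with $T_s^nI_u\supset(\beta-\varepsilon/n,\beta+\varepsilon/n)$ such that $D_s(u')\ge\varepsilon|u'|-\sigma n$ for all subwords $u'$ of $u$.

Let $E_k$ be the set of parameters without connection for which there is $\varepsilon>0$ with the following property: for every $\sigma>0$ there are arbitrarily large $n$ such that at least $k$ division points are $(n,\varepsilon,\sigma)$-exposed.
\end{definition}

\begin{proposition}\label{prop:step}
Let $0\le k<d-1$ and let $s_0\in E_k$ be an interior parameter. There are $\varepsilon'>0$, a sequence of integers $n\to\infty$, numbers $\sigma_n\to0$ and intervals $J_n$ centred at $s_0$ with $|J_n|\to0$ such that the following holds. At every $s\in J_n$ without connection, outside a set of measure $|J_n|/2$, there is $N\ge n-1$ for which $k+1$ division points are $(N,\varepsilon',\sigma_n)$-exposed.
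\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:rec} assuming Proposition~\ref{prop:step}]
Suppose that $E_k\setminus E_{k+1}$ has positive measure for some $k<d-1$. For $s$ in this set and $j\ge1$ there is $i=i(s,j)$ such that for no $N\ge i$ are $k+1$ points $(N,1/j,1/i)$-exposed. Removing a set of small measure for each $j$, we find a subset of positive measure on which every function $i(\cdot,j)$ is bounded. Proposition~\ref{prop:step} fails at a density point belonging to this subset. Since $E_0$ contains all parameters without connection, almost all of them therefore lie in $E_{d-1}$.

Let $s\in E_{d-1}$. For arbitrarily large $n$, every downward separatrix of $x_s$ begins with the axis of an immersed rectangle of width $\gg1/n$ and height $\gg n$ without singularities in its interior. A non-horizontal saddle connection enters one of these rectangles at its upper endpoint, and must leave it. So every saddle connection $\gamma$ has $|\xi(\gamma)|\gg1/n$ or $|\zeta(\gamma)|\gg n$. Hence the surfaces $g_{\log n}x_s$ lie in a compact set.
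\end{proof}

\subsection{The positively sheared part}
Fix $s_0\in E_k$. Let $\Gamma$ be a graph whose vertices are $n$-words and whose edges are $(n+1)$-words. A word of length at least $n$ is \emph{admissible} if all its subwords of length $n$ are vertices. A \emph{leak} is an $(n+1)$-word exactly one of whose two subwords of length $n$ is a vertex. Admissible words and leaks are not required to occur.

\begin{lemma}\label{lem:graph}
There are $c,\alpha,\eta>0$ and, along a sequence $n\to\infty$, non-empty graphs $\Gamma=\Gamma_n$ with the following properties at $s_0$.
\begin{enumerate}
\item Every vertex and every edge has width at least $2\eta/n$. The vertices of each connected component have total width at least $2\alpha$.
\item Every subword $u$ of an admissible word has $D_{s_0}(u)\ge2c|u|-o(n)$.
\item Every leak has width $o(1/n)$.
\item There are $k$ division points $\beta=l_b$, each with a vertex $v_\beta$ such that appending either of the letters $b-1$ and $b$ to $v_\beta$ gives an edge.
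\end{enumerate}
The error terms are uniform in the words.
\end{lemma}

\begin{proof}
By assumption there are $\varepsilon>0$ and, along a sequence of $n$, division points $\beta$, $k$ in number, with $2n$-words $u_\beta$ such that
\begin{equation}\label{eq:ubeta}
T^{2n}I_{u_\beta}\supset V_\beta:=(\beta-\varepsilon/n,\beta+\varepsilon/n),\qquad D_{s_0}(u')\ge\varepsilon|u'|-o(n)
\end{equation}
for all subwords $u'$ of $u_\beta$. Put $c=\frac14\min(\varepsilon,q_0)$.

Let $\psi$ equal $\omega_a'(s_0)$ on $I_a$. Write $A_p\psi=\frac1p\sum_{i<p}\psi\circ T^i$ and $F=A_pA_p\psi$. Then $F$ is a weighted average of $\omega'$ over the first $2p-1$ letters, and so it can be evaluated on any $(2p-1)$-word. By the mean ergodic theorem,
\[
\|F\circ T-F\|_1=\tfrac1p\|(A_p\psi)\circ T^p-A_p\psi\|_1=o(1/p).
\]
Let $p/n$ tend to zero so slowly that this is $o(1/n)$ and the error in \eqref{eq:ubeta} is $o(p)$. Averaging over levels, we find $\gamma\in[2c,3c]$ for which $Y=\{F>\gamma\}$ satisfies $|Y\triangle T^{-1}Y|=o(1/n)$. Since $\int F\ge4c$ and $F\le B$, we have $|Y|\ge c/B$.

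Call an $n$-word \emph{positive} if $F>\gamma$ on all its subwords of length $2p-1$. The positive words have total width at least $|Y|-n|Y\triangle T^{-1}Y|\ge c/B-o(1)$. An $(n+1)$-word joining a positive and a non-positive word has width $o(1/n)$. The subwords of $u_\beta$ of length $n$ are positive by \eqref{eq:ubeta}.

By Lemma~\ref{lem:three}, along a subsequence there is $\eta>0$ such that every $(n+1)$-word has width either at least $2\eta/n$ or $o(1/n)$. The words of the first kind, with their endpoints, form a graph with at most $3d$ components. The $n$-words outside this graph have total width $o(1)$. In each component either all vertices are positive or none is. Let $\Gamma$ be the union of the positive components whose vertices have total width at least $2\alpha:=\min(\varepsilon,c/(4dB))$. Then $\Gamma$ is non-empty, and (1) and (3) hold. Summing the inequality $F>\gamma$ over all positions in $u$ gives $D_{s_0}(u)\ge\gamma|u|-O(p)$, which is (2).

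For (4), let $v_\beta$ consist of the last $n$ letters of $u_\beta$. Its two extensions, and all subwords of $u_\beta$ of length $n+1$, have width at least $\varepsilon/n$. So they are edges of one positive component. The cylinders of its vertices cover $T^{-j}V_\beta$ for $n\le j\le2n$. The middle halves of these intervals are disjoint. Otherwise some $T^{-j}$ with $1\le j\le n$ would translate $V_\beta$ by less than $\varepsilon/n$, and $T^{-j}V_\beta$ would contain $\beta$ in its interior, contrary to \eqref{eq:ubeta}. Thus the component has total width at least $\varepsilon$ and belongs to $\Gamma$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}
The idea is that the widest leak is cut off by a new division point, which becomes exposed at the time scale reciprocal to the width of that leak.

Take $n$ large in the sequence of Lemma~\ref{lem:graph}, and let $\phi(s)$ be the maximal width of a leak at $s$. This function is $4Bn$-Lipschitz. Put $\kappa=\eta/(16B)$ and $J=J_n=[s_0-\kappa n^{-2},s_0+\kappa n^{-2}]$. Throughout $J$, vertices and edges have width at least $\eta/n$, components have total width at least $\alpha$, and $\phi\le\eta/(2n)$. As $\omega'$ is continuous,
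\begin{equation}\label{eq:pos}
D_s(u)\ge\tfrac32c|u|-o(n)\qquad(s\in J)
\end{equation}
for all subwords $u$ of admissible words. The derivatives of $L_0-L_m$ and $R_0-R_m$ for a word $w$ are $D_s(w)+O(B)$. So all admissible words are $c$-fast on $J$. From now on we consider only parameters $s$ without connection.

\begin{claim}\label{cl:fork}
If $\phi=\phi(s)>0$, there are $k+1$ division points $\beta$, each with a vertex $v$ such that $T_s^nI_v\supset(\beta-\frac{\phi}{2d},\beta+\frac{\phi}{2d})$.
\end{claim}

\begin{proof}
The $k$ points of Lemma~\ref{lem:graph}(4) qualify. Since $T_s$ preserves length, the leaks starting at a vertex have the same total width as those ending at one, and this total is at least $\phi$. If a leak $vb$ starting at a vertex $v$ occurs, it is narrower than $v$, so $T_s^nI_v$ is cut by a division point. There are at most $2d$ such leaks, and one of them, $vb$, has width at least $\phi/(2d)$.

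The interval $T_s^nI_v$ has length at least $2\phi$ and meets $I_b$ in length at most $\phi<\lambda_b$. So it extends by at least $\phi$ beyond an endpoint $\beta$ of $I_b$, and this $\beta$ qualifies. If it were one of the first $k$ points, then $v=v_\beta$, and $vb$ would be an edge of $\Gamma$ rather than a leak.
\end{proof}

Fix $\Lambda\ge4$ with $320(3d+1)d^2B/(c\Lambda)\le\frac1{10}$. Put $\Theta=\Lambda^{3d+1}$ and $N(\rho)=\lfloor\alpha/(2d\Theta\rho)\rfloor$. A \emph{$\Gamma$-interval} is an interval contained in the cylinder of a vertex.

\begin{claim}\label{cl:life}
Let $J'\subset J$ be an interval, $m_0\ge n$ and $0<\Theta\rho\le\min(\eta/n,m_0|J'|)$. For $s\in J'$ outside a set of measure $|J'|/10$ the following holds. If $\phi(s)<\rho$ and all $\Gamma$-intervals of length at most $\Theta\rho$ have lifetime at least $m_0$, then all $\Gamma$-intervals of length at most $\rho$ have lifetime at least $N(\rho)$.
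\end{claim}

\begin{proof}
Discard the parameters at which an admissible word of length at least $m_0$ is $(\Lambda^i\rho,\frac12\Lambda^{i+1}\rho)$-pinched for some $0\le i\le3d$. By Lemma~\ref{lem:rare} they have measure at most $|J'|/10$.

Let $s$ be a remaining parameter satisfying the hypotheses. We may assume $N=N(\rho)>m_0$. By Lemma~\ref{lem:three}, for one of the numbers $\delta=\Lambda^i\rho$ no $N$-word has width in $[\delta,\Lambda\delta)$. A word which contains a vertex and is wider than $\phi(s)$ contains no leak, so it is admissible. Lemma~\ref{lem:slide} now shows that, for each vertex $v$, either all or none of the intervals of length $\delta$ in $I_v$ have lifetime at least $N$.

The same alternative holds at both ends of an edge, since the cylinder of the edge contains an interval $U$ of length $\delta$, and $U$ and $T_sU$ have equal lifetimes. The set of $x$ for which $[x,x+\delta)$ lies in no cylinder of an $N$-word has measure at most $dN\delta\le\alpha/2$. So every component has a vertex of the first kind, and therefore all vertices are of the first kind. Finally, a $\Gamma$-interval of length at most $\rho$ lies in one of length $\delta$.
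\end{proof}

Let $M=\lceil16B\Theta\rceil$. Fix $\varepsilon_1>0$, independent of $n$, so small that $\Theta\varepsilon_1\le\kappa$ and $N(\varepsilon_1/n)\ge Mn$. Put $\varepsilon_2=\varepsilon_1/(2\Theta)$. We distinguish three cases. In each of them the words we produce are subwords of admissible words, so \eqref{eq:pos} supplies the lower bound on $D_s$ required for exposure.

\emph{Case 1: $\phi(s)=0$.} By strong connectivity every occurring $n$-word is a vertex. As there is no connection, each division point is interior to $T_s^{n-1}I_u$ for some $(n-1)$-word $u$. Both resulting extensions of $u$ have width at least $\eta/n$. So all $d-1$ points are exposed, with $N=n-1$.

\emph{Case 2: $\phi(s)\ge\varepsilon_2/n$.} Claim~\ref{cl:fork} gives $k+1$ exposed points, with $N=n$.

\emph{Case 3: $s$ lies in $O=\{0<\phi<\varepsilon_2/n\}$.} First apply Claim~\ref{cl:life} with $J'=J$, $m_0=n$ and $\rho=\varepsilon_1/n$. Outside a set $X$ of measure $|J|/10$, it shows that for $s\in O$ all $\Gamma$-intervals of length at most $\varepsilon_1/n$ have lifetime at least $Mn$.

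Next, for $s_1\in O$ let $J(s_1)$ be the set of points of $J$ within distance $\phi(s_1)/(8Bn)$ of $s_1$, and put $\rho=2\phi(s_1)$. Then $\rho/4\le\phi<\rho$ on $J(s_1)$, and
\[
\Theta\rho\le\min(\varepsilon_1/n,\ Mn|J(s_1)|).
\]
Apply Claim~\ref{cl:life} with $J'=J(s_1)$ and $m_0=Mn$. For $s\in (O\cap J(s_1))\setminus X$ outside a set of measure $|J(s_1)|/10$, all $\Gamma$-intervals of length $\rho$ have lifetime at least $N=N(\rho)\ge n$.

For such $s$, and for $\beta,v$ as in Claim~\ref{cl:fork}, choose $U\subset I_v$ of length $\rho$ such that $T_s^nU$ contains the $\phi(s)/(2d)$-neighbourhood of $\beta$. The life of $U$ ends at time $n-1$, so it contains the times $n-N,\ldots,n-1$. The word read at these times ends with $v$ and is wider than $\phi(s)$, so it is admissible. Moreover $N\phi(s)/(2d)\ge\alpha/(32d^2\Theta)$. So the $k+1$ points are exposed.

Every compact subset of $O$ is covered by finitely many intervals $J(s_1)$ with multiplicity at most two. Hence the parameters in $O$ at which the conclusion fails have measure at most $\frac3{10}|J|$. The proposition follows with $\varepsilon'=\min\{c,\eta/2,\varepsilon_2/(2d),\alpha/(32d^2\Theta)\}$. \qed

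\section{Shadowing and unipotent invariance}\label{sec:shadow}

\subsection{Straightening the curve}
Let $s_0$ be a parameter of non-zero flux such that $x_{s_0}$ is recurrent. After a $C^2$ change of parameter near $s_0$ we have $\langle\xi,\xi'\rangle=1$. The next lemma is a variant of the realization theorem of \cite{MW}.

\begin{lemma}\label{lem:straight}
On a neighbourhood of $s_0$ there is a $C^1$ curve $y_s\in\cH$ with periods $\xi(s)+i\xi'(s)$ such that $\dist(g_tx_s,g_ty_s)\to0$ as $t\to\infty$ whenever $x_s$ is recurrent.
\end{lemma}

\begin{proof}
Put $w(s)=\xi'(s)-\zeta(s)$, so that $\langle w(s),\xi(s)\rangle=0$. If $x_s$ is recurrent, (N3) shows that $e^{-t}\|w(s)\|_{g_tx_s}\to0$ along the visits to a suitable compact set. Choose a large such time $t$ for $s_0$. For $s$ near $s_0$, the straight segment from $g_tx_s$ with displacement $ie^{-t}w(s)$ lies in the chart at $g_tx_{s_0}$. Its image under $g_{-t}$ is a path with constant real periods from $x_s$ to a surface $y_s$ with the required periods. If $x_s$ is recurrent, the length of the $g_t$-image of this path tends to zero along the visits, and by (N2) it is non-increasing.
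\end{proof}

Countably many such neighbourhoods cover all parameters $s_0$ as above. By Theorem~\ref{thm:rec}, it therefore suffices to study $y_s$ for almost every $s$ such that $y_s$ is recurrent, with $s$ in a compact dyadic interval $J$ inside one of them. Put
\[
\ell=\tfrac12\log2,\qquad z_n(s)=g_{n\ell}\,y_s .
\]
For large $n$, let $\cF_n$ be the partition of $J$ into dyadic intervals of length $2^{-n}$.

\begin{lemma}[Shadowing]\label{lem:shadow}
If $|r|\le1$, $m\ge0$ and $s,s+r2^{-n}\in J$, then
\[
\dist\big(z_{n+m}(s+r2^{-n}),\,g_{m\ell}u_rz_n(s)\big)\ll2^{m-n}.
\]
The estimate holds for the marked surfaces.
\end{lemma}

\begin{proof}
Let $\epsilon=r2^{-n}$. The periods of $u_\epsilon y_s$ are $\xi(s)+\epsilon\xi'(s)+i\xi'(s)$. So $u_\epsilon y_s$ is joined to $y_{s+\epsilon}$ by a real segment of length $O(\epsilon^2)$ followed by an imaginary segment of length $O(|\epsilon|)$. Apply $g_{(n+m)\ell}$, and use (N1) for the first segment and (N2) for the second. Finally, $g_{n\ell}u_\epsilon=u_rg_{n\ell}$.
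\end{proof}

\subsection{Averaging}
Write $m_n=\lfloor\sqrt n\rfloor$.

\begin{lemma}\label{lem:avg}
Let $X_n$ be uniformly bounded measurable functions on $J$ whose oscillation on the atoms of $\cF_{n+m_n}$ tends to zero uniformly. Then, almost everywhere,
\[
\frac1N\sum_{n\le N}\big(X_n-\EE(X_n\mid\cF_{n-m_n})\big)\to0 .
\]
\end{lemma}

\begin{proof}
We may replace the summand by $\EE(X_n\mid\cF_{n+m_n})-\EE(X_n\mid\cF_{n-m_n})$. Two of these with indices at most $N$ are orthogonal once the indices differ by more than $2\sqrt N$. So the average has second moment $O(N^{-1/2})$. The Borel--Cantelli lemma gives convergence along the cubes, which suffices as the summands are bounded.
\end{proof}

For $0\le k\le2g$ let $\PP_k$ be the flat bundle over $\cH$ with fibre $\PP(\wedge^kH^1(S;\R))$. The group $\SL_2(\R)$ acts on it by parallel transport. Note that $\PP_0=\cH$. Let $v_n:J\to\wedge^kH^1(S;\R)\setminus\{0\}$ be $\cF_n$-measurable for all $n$, and $\cF_{n-m_n}$-measurable for $n$ in a set of density one. Put $\hat z_n(s)=(z_n(s),[v_n(s)])$.

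For $\varphi\in C_c(\PP_k)$, the functions $X_n=\varphi(\hat z_n)$ satisfy the hypothesis of Lemma~\ref{lem:avg}, because $z_n$ is $O(2^n)$-Lipschitz. For $n$ in the set of density one, Lemma~\ref{lem:shadow} and uniform continuity give
\begin{equation}\label{eq:cond}
\EE(X_n\mid\cF_{n-m_n})(s)=\int_{r_0}^{r_0+1}\varphi\big(g_{m_n\ell}u_rz_{n-m_n}(s),[v_n(s)]\big)\,dr+o(1),
\end{equation}
where $r_0\in[-1,0]$ depends on $s$ and $n$.

\begin{proposition}[Unipotent invariance]\label{prop:uni}
For almost every $s$, for all $\varphi\in C_c(\PP_k)$ and all $\tau\in\R$,
\[
\frac1N\sum_{n\le N}\big(\varphi(u_\tau\hat z_n(s))-\varphi(\hat z_n(s))\big)\to0 .
\]
\end{proposition}

\begin{proof}
By separability it suffices to treat a single pair $\varphi,\tau$. Apply Lemma~\ref{lem:avg} and \eqref{eq:cond} to $\varphi\circ u_\tau-\varphi$. Since $u_\tau g_{m\ell}=g_{m\ell}u_{2^{-m}\tau}$, the integral is $O(2^{-m_n})$.
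\end{proof}

A \emph{limit measure} of $s$ is a weak-$*$ limit point of $\frac1T\int_0^T\delta_{g_ty_s}\,dt$ as $T\to\infty$. It has the form $\frac1\ell\int_0^\ell(g_t)_*\mu'\,dt$, where $\mu'$ is a limit point of $\frac1N\sum_{n\le N}\delta_{z_n(s)}$. By the case $k=0$ of the proposition, all limit measures of almost every $s$ are $P$-invariant.

\section{Invariant submanifolds and Birkhoff genericity}\label{sec:birk}

\subsection{The dichotomy}
Let $\cN\subsetneq\cH$ be closed and $\SL_2(\R)$-invariant, and let $f=f_\cN$.

\begin{proposition}\label{prop:dich}
There are $\kappa,C>0$ such that almost every $s\in J$ satisfies one of the following.
\begin{enumerate}
\item $f(z_n(s))>2^{\kappa n}$ for all large $n$. In this case all limit measures of $s$ are supported on $\cN$.
\item $f(z_n(s))\le n^C$ for all large $n$, and all limit measures of $s$ give mass one to $\cH\setminus\cN$.
\end{enumerate}
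\end{proposition}

In the first case we say that $s$ is \emph{attracted} to $\cN$.

\begin{proof}
Let $G_n=\{s:f(z_n(s))\le2^{\kappa n}\}$. Consider an atom of $\cF_n$ containing a point $s_1\in G_n$. If $\kappa$ is small, (M3) gives
\[
\int_{-1}^1f(g_{m\ell}u_rz_n(s_1))\,dr\le2C_0\qquad(n/4\le m\le n/2).
\]
So, outside a set of $r$ of measure $O(n^{-2})$, the integrand is at most $n^3$ for all these $m$. The error in Lemma~\ref{lem:shadow} is $O(2^{-n/2})$. By Lemma~\ref{lem:stable}, the bound
\begin{equation}\label{eq:good}
f(z_{n'}(s))\le n^{3C_1}\qquad\text{for all }n'\in[\tfrac54n,\tfrac32n]
\end{equation}
holds on the atom outside a subset of relative measure $O(n^{-2})$. We sum over the atoms and apply the Borel--Cantelli lemma. For almost every $s$ and all large $n$, the condition $s\in G_n$ then implies \eqref{eq:good}, and in particular $s\in G_{n'}$ for all $n'\in[\frac54n,\frac32n]$.

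If (1) fails, we can start at some large $n$ and iterate. The successive ranges of indices eventually overlap, so they cover all large integers. This gives the bound in (2), with $C=3C_1$.

For an integer $R$, choose $\varphi\in C_c(\cH\setminus\cN)$ with $0\le\varphi\le1$ and $\varphi=1$ on $\{f\le R\}$. Then $\varphi\ge1-f/R$. If $f(z_n(s))\le n^C$ for large $n$, (M3) shows that the integral in \eqref{eq:cond} is at least $1-C_0/R-o(1)$. By Lemma~\ref{lem:avg}, for almost every such $s$ all limits of the discrete averages give $\cH\setminus\cN$ mass at least $1-C_0/R$. Letting $R\to\infty$ completes (2). In case (1) the orbit eventually leaves every compact subset of $\cH\setminus\cN$, which proves the assertion made there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Discard the null sets of Proposition~\ref{prop:uni} for $k=0$ and of Proposition~\ref{prop:dich} for the countably many $\cN$. Let $y_s$ be recurrent. Then $s$ is not attracted to the empty set, so its limit measures are $P$-invariant probability measures. By Theorem~\ref{thm:EMM}, each is a countable convex combination of measures $\nu_\cM$.

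If $\nu_\cM$ has positive weight in one of them, then $\cM=\cH$ or $s$ is attracted to $\cM$. In both cases \emph{every} limit measure of $s$ is supported on $\cM$. Thus any two submanifolds which appear, in the same or in different limit measures, contain each other. So there is a single limit measure, and it has the form $\nu_{\cM(s)}$. By Lemma~\ref{lem:straight}, $x_s$ is Birkhoff generic for it as well.
\end{proof}

\subsection{Attracted parameters}
We now convert growth of $f_\cN$ into proximity to $\cN$.

\begin{lemma}\label{lem:poly}
Let $\cN\ne\emptyset$ and $K=\{f_\emptyset\le R\}$, with $R$ sufficiently large. There is $C$ such that $f_\cN(x)\le C\dist(x,\cN)^{-C}$ for $x\in K$.
\end{lemma}

\begin{proof}
We find $T$ with the following property: if $x\in K$ and $\rho=\dist(x,\cN)>0$ is small enough, then some $h=g_Tu_r$ with $r\in[0,1]$ satisfies $hx\in K$ and $\dist(hx,\cN)\ge2\rho$. After $O(\log(1/\rho))$ such steps we reach a fixed compact subset of $\cH\setminus\cN$, and the lemma follows from (M1) and (M2).

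Apply (M3) to $f_\emptyset$ and use Markov's inequality. If $R$ and then $T$ are large, then for $r$ in a subset of $[0,1]$ of measure at least $\frac12$ we have $g_Tu_rx\in K$, and the orbit of $u_rx$ spends at least half of the time $[0,T]$ in $K$. For such $r$, property (N3) applies with a constant $\eta$ which tends to zero as $T\to\infty$. The implied constants below do not depend on $T$.

Suppose that $\dist(hx,\cN)<2\rho$ for one of these $r$. Then there is $x'\in\cN$ such that the periods of $hx'$ and $hx$ differ by a vector $v$ with $\|v\|_{hx}\ll\rho$. If $\rho$ is small in terms of $T$, then $x'$ lies on one of the boundedly many sheets $L\otimes\C$ in the chart at $x$. Let $\xi+i\zeta$ be the periods of $x$, and write
\[
\operatorname{Re}v=\epsilon\,e^T(\xi+r\zeta)+w,\qquad\langle w,\zeta\rangle=0 .
\]
As $hx\in K$, we have $|\epsilon|\ll\rho$ and $\|w\|_{hx}\ll\rho$. The real periods of $hx'$ lie in $L$, so $(1+\epsilon)(\xi+r\zeta)+e^{-T}w\in L$. By (N3), $\xi+r\zeta$ is within $O(\eta\rho)$ of $L$ in the norm $\|\cdot\|_x$.

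If this holds for two values $r,r'$ and the same $L$, then both $\xi$ and $\zeta$ are within $O(\eta\rho/|r-r'|)$ of $L$. Since $\dist(x,\cN)=\rho$, this forces $|r-r'|\ll\eta$. So the unsuitable $r$ have measure $O(\eta)$, which is less than $\frac12$ for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
We show that $y_s\in\cM(s)$ for almost every $s$ with $y_s$ recurrent. Together with Lemma~\ref{lem:straight}, this gives both assertions. We may assume that $\cM=\cM(s)\ne\cH$, so that $s$ is attracted to $\cM$.

Let $\cM'$ be the set of points of $\cM$ which lie on two distinct sheets. It is closed, invariant and $\nu_\cM$-null, so $s$ is not attracted to it. Take $K$ as in Lemma~\ref{lem:poly}, large enough to contain the images under $g_{[-\ell,0]}$ of a neighbourhood of a point of $\cM$. By Birkhoff genericity, consecutive times $n<n'$ at which $z_n=z_n(s)$ visits $K$ satisfy $n'-n=o(n)$. By Proposition~\ref{prop:dich} and Lemmas~\ref{lem:poly} and~\ref{lem:stable}, there are $\kappa_1,C>0$ such that at all late visits
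\[
\dist(z_n,\cM)\le2^{-\kappa_1n},\qquad\dist(z_n,\cM')\ge n^{-C}.
\]
Finitely many charts cover $K$, and each contains finitely many sheets. A point within $\epsilon$ of two of these linear subspaces is within $O(\epsilon)$ of their intersection. So at a late visit exactly one sheet $L_n\otimes\C$ passes within $2^{-\kappa_1n/2}$ of $z_n$.

Take a point of this sheet within $2^{-\kappa_1n}$ of $z_n$, and flow it to the next visit $n'$. By (N1) it arrives within $2^{-\kappa_1n+o(n)}$ of $z_{n'}$, on a sheet with the same tangent space. Hence, in the marking carried along the orbit, $L_n$ is eventually equal to a fixed subspace $L$.

Taking real parts at a late visit gives $e^{n\ell}\xi(s)\in L+w_n$ with $\|w_n\|_{z_n}\to0$. By (N2), $\|e^{-n\ell}w_n\|_{y_s}\le\|w_n\|_{z_n}$. Therefore $\xi(s)\in L$. There are countably many possible $L$, and $\xi'(s)\in L$ at every non-isolated point of $\{s:\xi(s)\in L\}$. So, outside a countable set of $s$, the periods of $z_n$ lie in $L\otimes\C$. At a late visit $z_n$ then lies on the sheet, and $y_s\in\cM$.
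\end{proof}

\section{Oseledets genericity}\label{sec:osel}

Fix an affine invariant submanifold $\cM$, with self-intersection set $\cM'$. Let $E\subset J$ be the set of $s$ for which $y_s$ lies in $\cM$ and is Birkhoff generic for $\nu_\cM$. The $\SL_2(\R)$-orbits of these surfaces avoid $\cM'$. Write $\chi_k=\theta_1(\cM)+\dots+\theta_k(\cM)$. We use two results.
\begin{itemize}
\item (Filip \cite{Fi}.) Over $\cM$, the bundle $\wedge^kH^1(S;\R)$ is a direct sum of continuous $\SL_2(\R)$-invariant subbundles which are irreducible, in the sense that they have no non-zero proper measurable invariant subbundle. Let $V$ be a summand with top exponent $\chi_k$.
\item (Bonatti, Eskin and Wilkinson \cite{BEW}.) For such an irreducible bundle $V$, every $P$-invariant probability measure on $\PP(V)$ which projects to $\nu_\cM$ is carried by the top Lyapunov subspaces of $g_t$.
\end{itemize}
The bundle $V$ need not be flat, so a vector chosen in it at one point of the curve need not lie in it at nearby points. For this reason we choose new vectors at the times $t_j=n_j\ell$, where $n_j=\lfloor(9/8)^j\rfloor$. For $t\le t'$ put $A_k(t,t')=\wedge^kA(t'-t,g_ty_s)$.

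\begin{lemma}\label{lem:blocks}
For almost every $s\in E$ and all $k$,
\begin{align}
\log\|A_k(t,t')\|&\le\chi_k(t'-t)+o(t')\quad\text{uniformly in }0\le t\le t',\label{eq:upper}\\
\log\|A_k(t_j,t_{j+2})\|&\ge\chi_k(t_{j+2}-t_j)-o(t_j).\label{eq:lower}
\end{align}
\end{lemma}

\begin{proof}
The function $\Phi_\tau=\tau^{-1}\log\|\wedge^kA(\tau,\cdot)\|$ is bounded and continuous, and $\int\Phi_\tau\,d\nu_\cM\to\chi_k$ as $\tau\to\infty$. By subadditivity, the left side of \eqref{eq:upper} is at most the integral of $\Phi_\tau$ along the orbit from $t$ to $t'$, plus $O(\tau)$. So \eqref{eq:upper} follows from Birkhoff genericity.

For \eqref{eq:lower} we treat even and odd $j$ separately. In each atom $D$ of $\cF_{n_j}$ which meets $E$, choose $s_D\in D\cap E$ and a non-zero vector $v_D\in V(y_{s_D})$. On other atoms choose $v_D\neq0$ arbitrarily. Put $v_n(s)=v_D$ for $s\in D$ and $n_j\le n<n_{j+2}$. These functions satisfy the measurability conditions of \S\ref{sec:shadow}.

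For $s\in E$, let $\hat\mu_j$ be the distribution of $(g_ty_s,[v_{n_j}(s)])$ with $t$ uniform in $[t_j,t_{j+2}]$. The length of this interval is comparable to $t_{j+2}$. So the projections of $\hat\mu_j$ converge to $\nu_\cM$. By Proposition~\ref{prop:uni}, for almost every $s\in E$ each limit point $\hat\mu$ of $(\hat\mu_j)$ is a $P$-invariant probability measure on $\PP_k$.

We claim that $\hat\mu$ is carried by $\PP(V)$. For large $j$ we have $n_{j+2}\le\frac32n_j$. By Lemma~\ref{lem:shadow}, for $s\in D$ and $t\in[t_j,t_{j+2}]$ the surface $g_ty_s$ is within $O(2^{-n_j/2})$ of a point on the $\SL_2(\R)$-orbit of $y_{s_D}$. At that point $v_D$ lies in $V$, by invariance. The claim follows because $V$ is continuous on $\cM\setminus\cM'$ and $\cM'$ is null.

Thus $\hat\mu$ is carried by the top Lyapunov subspaces of $V$. Consider the bounded continuous function $(x,[v])\mapsto\log(\|v\|_{g_1x}/\|v\|_x)$, formed with Hodge norms. By the ergodic theorem its $\hat\mu$-integral is $\chi_k$. So its $\hat\mu_j$-integrals tend to $\chi_k$. Up to $o(1)$, these are the growth rates of $v_{n_j}(s)$ on $[t_j,t_{j+2}]$. This proves \eqref{eq:lower}.
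\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $s$ be as in Lemma~\ref{lem:blocks}. The two estimates imply that $\log\|A_k(t_j,t_{j+1})\|=\chi_k(t_{j+1}-t_j)+o(t_j)$ for all $k$. This determines all singular values on these blocks up to factors $e^{o(t_j)}$.

Suppose first that $\theta_k(\cM)>\theta_{k+1}(\cM)$, and let $B_j$ be $A_k(t_j,t_{j+1})$ divided by its norm. There are $\gamma>0$ and maps $\Pi_j$ of rank one and norm one such that
\[
\|B_j-\Pi_j\|\le e^{-\gamma t_j},\qquad\|B_{j+1}B_j\|\ge e^{-o(t_j)}
\]
for large $j$. If $e_j$ is a unit vector in the image of $\Pi_j$, then $\|\Pi_{j+1}e_j\|=\|\Pi_{j+1}\Pi_j\|\ge e^{-o(t_j)}$.

Let $w$ be a unit vector within $e^{-\gamma t_j/2}$ of $\pm e_j$. Then $\|B_{j+1}w\|\ge e^{-o(t_j)}$, and the direction of $B_{j+1}w$ is within $e^{-\gamma t_{j+1}+o(t_j)}\le e^{-\gamma t_{j+1}/2}$ of $\pm e_{j+1}$. We start at a large index and iterate. As $t_j$ grows geometrically, the errors add up to $o(t_j)$, and
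\[
\log\|A_k(0,t_j)\|\ge\chi_kt_j-o(t_j).
\]
Applying \eqref{eq:upper} on $[t,t_j]$ extends this bound to all $t\in[t_{j-1},t_j]$.

For $k=0$ and $k=2g$ the lower bound is trivial. Between consecutive indices treated so far, $\chi_k$ is linear in $k$, while $\log\|A_k(0,t)\|$ is concave in $k$. So the lower bound holds for every $k$. With \eqref{eq:upper}, this shows that $y_s$ is Oseledets generic for $\nu_\cM$.

At late visits to a compact set, the Hodge norms of $g_tx_s$ and $g_ty_s$ are comparable by Lemma~\ref{lem:straight}. For a large compact set the gaps between visits are $o(t)$. So $x_s$ is Oseledets generic too. By \S\ref{sec:birk}, the countably many sets $E$ cover almost all parameters under consideration. This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Proof of the application}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thm:dev}]
Suspend $T_\lambda$ using a fixed suspension datum, rescaled vertically to area one \cite{Yo}. This gives an analytic family of surfaces $x_\lambda$ in a component $\cH$. It also gives an identification $\R^d\cong H^1(S,\Sigma;\R)$ under which $\xi=\lambda$.

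Every proper subspace of $\R^d$ meets $Z$ in a null set. So almost every $\lambda\in Z$ has no connection and lies in no tangent space of a proper affine invariant submanifold. Outside a closed null set, $Z$ is locally fibred by smooth curves of non-zero flux. By Theorem~\ref{thm:main} and Fubini's theorem, $x=x_\lambda$ is Birkhoff and Oseledets generic for $\nu_\cH$ for almost every $\lambda\in Z$. The remaining argument is that of Zorich \cite{Zo}.

Let $f=\Omega v$. Up to sign, the sum of $f$ along an orbit segment is the value of the class $v$ on the corresponding vertical segment, closed up inside the base interval. This identifies $\Omega\R^d$ with $H^1(S;\R)$. By Oseledets genericity and the deterministic form of the multiplicative ergodic theorem \cite[\S1]{Rue}, the Hodge norm of each $f\ne0$ at $g_tx$ is $e^{\theta(f)t+o(t)}$. Here $\theta(f)$ takes the values $\pm\theta_i$ according to a complete flag. Put $F_i=\{\theta(f)\le\theta_i\}$ for $i\le g$ and $F_{g+1}=\{\theta(f)<0\}$.

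Consider a small relatively compact neighbourhood of a surface in $\cH$ without horizontal or vertical saddle connections. On it, the initial unit segment of every rightward separatrix is embedded, and its vertical return times lie between two positive constants. By Birkhoff genericity, $g_tx$ visits this neighbourhood at times $\tau_j\to\infty$ with $1\le\tau_{j+1}-\tau_j=o(\tau_j)$. The return times of $T_\lambda$ to $I^{(j)}=[0,e^{-\tau_j})$ are then comparable to $e^{\tau_j}$. The first return loops generate $H_1(S;\mathbb Z)$ and have bounded length on $g_{\tau_j}x$. Hence the largest absolute value of the sum of $f$ over a first return to $I^{(j)}$ is comparable to the Hodge norm of $f$ at $g_{\tau_j}x$. This gives the lower bound in the theorem.

Conversely, an orbit segment of length $N$ splits into $O(1)$ single steps and, for each $j$ with $e^{\tau_j}\ll N$, at most $O(e^{\tau_{j+1}-\tau_j})$ first returns to $I^{(j)}$. Therefore
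\[
\|S_Nf\|_\infty\ll1+\sum_{e^{\tau_j}\ll N}e^{\theta(f)\tau_j+o(\tau_j)} .
\]
The right side is at most $N^{\theta(f)+o(1)}$ if $\theta(f)>0$, and it is bounded if $\theta(f)<0$.
\end{proof}

\end{document}
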